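\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\chiinf}{\chi_{\inf}}
\newcommand{\chisup}{\chi_{\sup}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Geometric pressure with arbitrary critical sets]{Geometric pressure for interval maps with arbitrary critical sets}
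\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geometric pressure of every topologically transitive $C^\infty$ interval map is real analytic between the condensation and freezing points. At each such parameter there is a unique conformal measure and a unique equilibrium state, which is exponentially mixing up to a period. Nothing is assumed about critical or periodic points. The same holds for $C^{1+\alpha}$ maps with non-flat critical points. For general $C^r$ maps we prove analyticity as long as the entropy stays above $1/r$ times the maximal Lyapunov exponent, and we show that this threshold is sharp for every finite $r>1$. Without transitivity, the pressure in the same range is locally the maximum of finitely many analytic functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction. The main results}

This paper studies the pressure $P(t)$ of the potential $-t\log|f'|$, for a smooth map $f$ of a finite union of intervals restricted to its maximal invariant set $K$. Przytycki and Rivera-Letelier \cite[Theorem A]{PRL} proved that $P$ is real analytic on the interval $(t_-,t_+)$ between the condensation and freezing points, and described the conformal measures and equilibria there. Besides transitivity and positive entropy, they assumed that $f$ is $C^3$, that its critical points are non-flat, and that all periodic orbits in $K$ are hyperbolic repelling. We find out what is true when these three hypotheses are dropped.

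\medskip

1. The theorem holds for all $C^\infty$ maps. Critical points may be flat and uncountable in number, and periodic orbits may be indifferent. It also holds for $C^{1+\alpha}$ maps with non-flat critical points, hence for every generalized multimodal map of positive entropy in the sense of \cite{PRL}. This is Theorem A.

\medskip

2. For arbitrary $C^r$ maps, analyticity holds in an explicit range of $t$. A piecewise version holds without transitivity. This is Theorem B.

\medskip

3. That range cannot be enlarged. In particular Theorem A is false in the class $C^r$ for every finite $r$. This is Theorem C.

\medskip

Earlier results for general $t$ concern maps with finitely many branches of monotonicity and Koebe-type distortion bounds. Apart from \cite{PRL} and its predecessors \cite{BT,IT}, the closest is the work of Dobbs and Todd \cite{DT}. They obtain equilibria, statistical properties and regularity of the pressure for piecewise monotone maps with non-positive Schwarzian derivative.

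For arbitrary critical sets, the known results center on $t=0$. Buzzi \cite{Buz} proved that a $C^\infty$ interval map of positive entropy has finitely many ergodic measures of maximal entropy. Burguet \cite{Bur1}, improving \cite{BR}, proved existence and finiteness for $C^r$ maps with entropy above $r^{-1}\log\sup|f'|$. Ruette \cite{Ru} gave mixing $C^r$ maps with no such measure. Delplanque and Li proved entropic continuity of the Lyapunov exponent for $C^r$ maps of large entropy \cite{DL1}. Recently they also proved exponential mixing, in the $C^\infty$ case, for measures of maximal entropy and for equilibria of potentials of small supremum norm \cite{DL2}. If $f$ has a critical point in $K$, then $-t\log|f'|$ is unbounded for every $t\ne0$, so it is not among these potentials.

\subsection{Maps, pressure and related notions}

Throughout, $\hI$ is a finite union of pairwise disjoint non-degenerate compact intervals, and $f:U\to\R$ is a $C^1$ map on an open neighbourhood $U$ of $\hI$. We fix $\Lambda\ge e$ with $|f'|\le\Lambda$, shrinking $U$ if needed. We put
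$$
K:=\{x: f^n(x)\in\hI\text{ for all }n\ge0\},\qquad \Crit:=\{x\in\hI:f'(x)=0\}.
$$
\emph{We always assume that $f|_K$ has positive topological entropy.} The words transitive, mixing and exact, applied to $f$, refer to the topological dynamics of $f|_K$. A self-map of a compact interval is the case $K=\hI$.

For non-integer $r$, the class $C^r$ is the usual H\"older class. A critical point $c$ of a $C^{1+\alpha}$ map is \emph{non-flat} if near $c$ we have $f=f(c)\pm|\varphi|^\ell$, where $\ell>1$ and $\varphi$ is a $C^{1+\alpha}$ diffeomorphism with $\varphi(c)=0$. The sign may depend on the side of $c$.

For an invariant probability measure $\mu$ on $K$, let $h_\mu$ be its entropy and let $\chi_\mu:=\int\log|f'|\,d\mu$. Let $\sM$ be the set of ergodic $\mu$ with $\chi_\mu\ge0$. By Ruelle's inequality $h_\mu\le\max\{0,\chi_\mu\}$, it contains all ergodic measures of positive entropy. If $f$ is transitive it contains all ergodic measures, see Lemma~\ref{cover}. Let $\chiinf$ and $\chisup$ be the infimum and the supremum of $\chi_\mu$ over $\sM$, and define
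$$
P(t):=\sup\{h_\mu-t\chi_\mu:\mu\in\sM\}.
$$
An \emph{equilibrium state} at $t$ is a measure whose ergodic components attain this supremum. The \emph{condensation} and \emph{freezing} points are
$$
t_-:=\inf\{t:P(t)+t\chisup>0\},\qquad t_+:=\sup\{t:P(t)+t\chiinf>0\}.
$$
The two functions in braces are non-negative and monotone. So both are positive on $(t_-,t_+)$, while $P(t)=-t\chisup$ for $t\le t_-$ and $P(t)=-t\chiinf$ for $t\ge t_+$.

\begin{defi}
A measure $\mu$ on $K$ is \emph{$(t,p)$-conformal} if
$$
\mu(f(A))=\int_Ae^p|f'|^t\,d\mu
$$
for every Borel set $A\subset K$ on which $f$ is injective. Here $0\cdot\infty=0$.
\end{defi}

\begin{defi}
A \emph{branch of order $n\ge1$} on an open interval $V$ is a diffeomorphism $\phi$ of $V$ onto an interval such that $f^n\circ\phi$ is the identity and the maps $\phi_k:=f^{n-k}\circ\phi$, $1\le k\le n$, take values in $\hI$. We write $m_\phi:=n$. Note that $\phi(V\cap K)=\phi(V)\cap K$. A point $x\in K$ is \emph{conical} if, for some $a>0$ and infinitely many $n$, it lies in the image of a branch of order $n$ on $B(f^n(x),a)$.
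\end{defi}

\begin{defi}
An invariant measure $\rho$ is \emph{exponentially mixing with period $d$} if $\rho=\frac1d\sum_{j<d}f^j_*\rho'$, where $\rho'$ is $f^d$-invariant and the correlations of H\"older functions under $(f^d,\rho')$ decay exponentially.
\end{defi}

The Central Limit Theorem is always meant for H\"older functions, with possibly zero variance.

\subsection{Statement of Theorem A}

\begin{thA}
Let $f$ be transitive. Assume that $f$ is $C^\infty$, or that $f$ is $C^{1+\alpha}$ for some $\alpha>0$ and has only non-flat critical points.
\begin{description}
\item[1. Analyticity] $P$ is real analytic on $(t_-,t_+)$.
\item[2. Conformal measure] For $t\in(t_-,t_+)$, the least $p$ admitting a $(t,p)$-conformal probability measure is $P(t)$. For $p=P(t)$ there is exactly one such measure $\mu_t$. It is non-atomic, ergodic, positive on non-empty open subsets of $K$, and carried by conical points.
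\item[3. Equilibrium state] For $t\in(t_-,t_+)$ there is a unique equilibrium state $\rho_t$. It is equivalent to $\mu_t$, and for $t\ge0$ its density is bounded away from $0$. It satisfies the Central Limit Theorem and is exponentially mixing with some period. If $f$ is topologically mixing, the period is $1$.
\end{description}
\end{thA}

The lower bound on the density is stated in \cite{PRL} for all $t$, but it cannot be kept for $t<0$. For $f(x)=2x^2-1$ on $[-1,1]$ and $-1<t<0$, the density is proportional to $(1-x^2)^{-t/2}$.

\subsection{Finite smoothness. Statement of Theorems B and C}

The function $P$ is convex. With $P'_\pm$ denoting its one-sided derivatives, put
$$
H(t):=\min\{P(t)-tP'_-(t),\ P(t)-tP'_+(t)\}.
$$
Thus $H(0)$ is the topological entropy. If $P$ is differentiable at $t$, then $H(t)$ is the entropy of every equilibrium state at $t$. Since $-P'_\pm\in[\chiinf,\chisup]$, we have $H>0$ on $(t_-,t_+)$.

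\begin{thB}
Let $f$ be of class $C^r$, $1<r\le\infty$, not necessarily transitive, and let $H(t_0)>\chisup/r$. If all critical points are non-flat, it is enough to assume $H(t_0)>0$.
\begin{enumerate}
\item Near $t_0$, the function $P$ is the maximum of finitely many real analytic functions.
\item The set of ergodic equilibrium states at $t_0$ is non-empty and finite. Each of them satisfies the Central Limit Theorem and is exponentially mixing with some period.
\item If $f$ is transitive, then $P$ is real analytic near $t_0$ and the equilibrium state is unique. If $f$ is topologically mixing, the period is $1$.
\end{enumerate}
\end{thB}

So for every $C^\infty$ interval map of positive entropy, the phase transitions are isolated in $(t_-,t_+)$. Without transitivity $P$ can have infinitely many phase transitions \cite{Do}.

\begin{thC}
Let $1<r<\infty$.
\begin{enumerate}
\item There are an exact $C^r$ map and $t_0\in(0,1)\cap(t_-,t_+)$ such that $H(t_0)=\chisup/r$, the pressure is not analytic at $t_0$, and there is no equilibrium state for $t\in(t_0,1]$.
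\item For every $a<1/r$ there is a $C^r$ self-map of $[0,1]$, topologically conjugate to the full tent map, with $(t_-,t_+)=\R$ and such that $P$ is not differentiable at some $t_0<0$ with $H(t_0)>a\chisup$.
\end{enumerate}
\end{thC}

\subsection{Remarks on the proof}

The hypotheses on smoothness enter only through one number, the distortion exponent $\gamma(f)$ of Definition~\ref{gamma}. We prove Theorem A for every $C^1$ map with $\gamma(f)=0$. We prove Theorem B whenever $\gamma(f)<\infty$ and $H(t_0)$ exceeds
\begin{equation}\label{hstar}
h_*:=\frac{\gamma(f)}{1+\gamma(f)}\,\chisup .
\end{equation}
The statements above then follow from Lemma~\ref{gammabound}.

The outline comes from \cite{PRL}: induce at good times, prove an exponential tail estimate, and apply \cite{MU} and \cite{Y}. Our good times, however, are a variant of the hyperbolic times of Alves \cite{Al}; compare Pinheiro \cite{Pi}. They need no Koebe principle. The Key Lemma shows that orbits with few good times carry entropy at most $h_*$, up to a small error. Its proof is a subdivision argument in the spirit of Yomdin \cite{Yo} and of the reparametrizations in \cite{Bur2,DL1}. H\"older's inequality turns this count into a tail estimate for all relevant $t$, so no estimate along critical orbits is needed.

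\section{Preliminaries}

\subsection{The distortion exponent}

Fix $\alpha\in(0,1]$. For $x\in U$, let $R(x)=R_\alpha(x)$ be the largest $a\in(0,1]$ such that $B(x,a)\subset U$, the derivative $f'$ does not vanish on $B(x,a)$, and
\begin{equation}\label{Rdef}
\big|\log|f'(y)|-\log|f'(z)|\big|\le(|y-z|/a)^\alpha\qquad\text{for }y,z\in B(x,a).
\end{equation}
Put $R(x)=0$ if there is no such $a$. If $a$ works at $x$, then $a-|x-x'|$ works at $x'$ whenever it is positive. Hence $R$ is $1$-Lipschitz.

\begin{defi}\label{gamma}
An interval $J$ is \emph{regular} if $0<|J|\le\inf_JR$. Let $N_\alpha(\delta)$ be the least number of regular intervals covering $\{x\in\hI:|f'(x)|\ge\delta\}$. The \emph{distortion exponent} of $f$ is
$$
\gamma(f):=\inf\{\gamma>0: N_\alpha(\delta)=O(\delta^{-\gamma})\text{ as }\delta\to0,\text{ for some }\alpha\}.
$$
\end{defi}

\begin{lemm}\label{gammabound}
If $f$ is $C^r$ with $r>1$, then $\gamma(f)\le1/(r-1)$, so $h_*\le\chisup/r$. If $f$ is $C^\infty$, or $C^{1+\alpha}$ with non-flat critical points, then $\gamma(f)=0$.
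\end{lemm}

\begin{proof}
In the non-flat case $\Crit$ is finite, and near a critical point
$$
\log|f'|=\log\ell+(\ell-1)\log|\varphi|+\log|\varphi'|.
$$
Hence $R(x)\ge b\min\{1,\dist(x,\Crit)\}$ on $\hI$ for some $b>0$. Where $|f'|\ge\delta$, this distance is at least a constant times $\delta^{1/\alpha}$. A dyadic subdivision around $\Crit$ gives $N_\alpha(\delta)=O(\log(1/\delta))$.

Now let $f$ be $C^r$ with $r<\infty$. Put $\alpha=\min\{1,r-1\}$ and $d=\lceil r\rceil-2$. Cut $\hI$ into $O(1/a)$ intervals $L$ of length at most $a:=a_0\delta^{1/(r-1)}$. For each $L$ write $f'=p+g$, where $p$ is the Taylor polynomial of $f'$ of degree $d$ at a point of $L$. If the constant $a_0$ is small, then on the $a$-neighbourhood of $L$ we have
$$
|g|\le\delta/100,\qquad |g(y)-g(z)|\le\delta(|y-z|/a)^\alpha .
$$

Let $x\in L$ with $|f'(x)|\ge\delta$, so that $|p(x)|\ge\delta/2$. Let $D(x)$ be the minimum of $a$ and the distance from $x$ to the complex zeros of $p$. The coefficients of $p$ are bounded independently of $L$ and $\delta$, so that distance is at least a constant times $\delta$. On $B(x,D(x)/2)$ we have $|p'/p|\le2d/D(x)$. Therefore on $B(x,bD(x))$, for a small constant $b$, we have $|f'|\ge|p(x)|/2$ and
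$$
\big|\log|f'(y)|-\log|f'(z)|\big|\le C(|y-z|/D(x))^\alpha ,
$$
where $C$ depends only on $d$. Decreasing $b$, we get $R(x)\ge bD(x)$.

A dyadic subdivision around the real parts of the at most $d$ zeros now covers all such $x\in L$ by $O(\log(1/\delta))$ regular intervals. Thus $N_\alpha(\delta)=O(\delta^{-1/(r-1)}\log(1/\delta))$. For $C^\infty$ maps let $r\to\infty$.
\end{proof}

From now on we assume $\gamma(f)<\infty$. We only use values of $\alpha$ for which $N_\alpha(\delta)$ is finite for all $\delta>0$. Then $R$ is bounded away from $0$ on each set $\{x\in\hI:|f'(x)|\ge\delta\}$.

\subsection{Lyapunov exponents and critical values}

\begin{lemm}\label{trunc}
For every $\eta>0$ there is $M_0>0$ such that, for all large $n$ and all $x\in K$,
$$
\log|(f^n)'(x)|\le\sum_{i<n}\max\{\log|f'(f^i(x))|,-M_0\}\le n(\chisup+\eta).
$$
\end{lemm}

\begin{proof}
The functions $\varphi_M=\max\{\log|f'|,-M\}$ are continuous. The sets of invariant probability measures with $\int\varphi_M\,d\mu\ge\chisup+\eta$ are compact and decrease with $M$. By monotone convergence their intersection is empty, so one of them is empty. If the assertion failed for this $M$, a limit of empirical measures would belong to it.
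\end{proof}

We use the theorem of Brin and Katok \cite{BK}. Let $B_n(x,a)$ be the set of $y\in K$ with $|f^i(y)-f^i(x)|<a$ for $0\le i<n$. If $\mu$ is ergodic and non-atomic, then for almost every $x$
\begin{equation}\label{BK}
\lim_{a\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu(B_n(x,a))=h_\mu .
\end{equation}

\begin{lemm}\label{sard}
If $\mu$ is ergodic and $h_\mu>h_*$, then $\mu(f^n(\Crit\cap K))=0$ for all $n\ge1$.
\end{lemm}

\begin{proof}
Let $\gamma>\gamma(f)$. Remove from $\hI$ a family of $O(\delta^{-\gamma})$ regular intervals covering $\{|f'|\ge\delta\}$. There remain $O(\delta^{-\gamma})$ intervals, which contain $\Crit$ and whose images have total length $O(\delta)$. So $f(\Crit)$ is covered by $O(\delta^{-\gamma})$ intervals of length $\delta^{1+\gamma}$. Hence it has Hausdorff dimension at most $h_*/\chisup$, and so do the Lipschitz images $f^n(\Crit\cap K)$.

By Lemma~\ref{trunc}, for $\lambda>\chisup$ some iterate $f^k$ satisfies $|(f^k)'|<e^{k\lambda}$ near $K$. So $B_n(x,a)$ contains $K\cap B(x,be^{-n\lambda})$, with $b>0$ independent of $n$. By \eqref{BK}, the lower local dimension of $\mu$ is at least $h_\mu/\chisup$ almost everywhere. Sets of smaller Hausdorff dimension are therefore null.
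\end{proof}

\subsection{A covering property}

For finitely many critical points the next lemma is contained in \cite[Appendix A]{PRL}, where the argument is credited mostly to Misiurewicz. The first step below follows that argument.

\begin{lemm}\label{cover}
Let $f$ be transitive. For every open interval $J$ meeting $K$ there is $N$ such that $K=\bigcup_{n\le N}f^n(J\cap K)$. Moreover, $\chi_\mu\ge0$ for every ergodic $\mu$.
\end{lemm}

\begin{proof}
As $K$ is infinite, transitivity implies that $K$ has no isolated points and that $f(K)=K$. We may assume $J\subset\hI$. Choose $y\in J\cap K$ whose orbit $y_n=f^n(y)$ is dense in $K$. No periodic point in $K$ is critical, since it would attract this orbit. Put
$$
W_0=J,\qquad W_{n+1}=f(W_n)\cap\hI,\qquad W^N=\bigcup_{n\le N}W_n .
$$
By the definition of $K$, we have $W_n\cap K=f^n(J\cap K)$.

\smallskip
\emph{Step 1.} Call two points equivalent if the closed interval between them lies in some $W^N$. The classes are intervals. Let $C_n$ be the class of $y_n$. If $f(C_n)\subset\hI$, then $f(C_n)\subset C_{n+1}$, so $C_n$ determines $C_{n+1}$. Otherwise $C_{n+1}$ contains a point of $\partial\hI$.

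Consider the finite family consisting of $C_0$ and the classes meeting $\partial\hI$. The sequence $(C_n)$ visits it infinitely often, and the list of classes between two consecutive visits is determined by the class at the first of them. So only finitely many classes occur, and their closures cover $K$.

\smallskip
\emph{Step 2.} A \emph{germ} is a point $x\in K$ together with a side from which $K$ accumulates at $x$. It is \emph{covered} if a closed neighbourhood of $x$ on that side lies in some $W^N$. If all germs are covered, compactness gives the first assertion. Suppose not, and let $E$ be the set of base points of uncovered germs. By Step 1, $E$ is finite.

Let $y_{n_j}$ tend to an uncovered germ at $e$. Along a subsequence, $y_{n_j-1}$ tends to a germ at a preimage of $e$. This germ is uncovered too. Indeed, the image of an interval covering it would contain the interval between $e$ and $y_{n_j}$, and the latter lies in $\hI$ for large $j$. Thus $E\subset f(E)$, so $f$ permutes $E$. The points of $E$ are periodic, hence not critical. Choose $k$ such that $f^k$ fixes each of them and is increasing near each of them. Repeating the argument $k$ times, we see that $y_{n_j-k}$ tends to the same germ as $y_{n_j}$.

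Apply this to the times $n_j$ at which the orbit comes closer to $e$, from the given side, than ever before. For large $j$, the point $z=y_{n_j-k}$ is close to $e$, and $f^k(z)$ lies between $e$ and $z$. Then the sequence $f^{ki}(z)$ is monotone and converges. This contradicts the density of the orbit.

\smallskip
\emph{Step 3.} The last assertion goes back to \cite{Pr}. If $\chi_\mu<0$, then $\int\varphi_M\,d\mu<0$ for some $M$. By Birkhoff's theorem and the continuity of $\varphi_M$, a typical point has a neighbourhood $J$ with $|f^n(J)|\to0$. Since $K=\bigcup_{j\le N}f^{n+j}(J\cap K)$ for all $n$, the set $K$ would be finite.
\end{proof}

\section{Inducing schemes}

\subsection{Good branches and good times}

Let $\Omega$ be the closure of the set of recurrent points of $f|_K$. It is forward invariant and carries all invariant measures. It equals $K$ if $f$ is transitive.

\begin{defi}
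A \emph{scheme} consists of numbers $\alpha\in(0,1]$ and $\theta,\e\in(0,1)$, a finite set $Q\subset\R$ with $f(Q\cap\hI)\subset Q$, and a family $\cV$ of components of $\R\setminus Q$, each shorter than $\e$ and meeting $\Omega$. Put $\hR:=\min\{1,R_\alpha/\e\}$. A branch $\phi$ on $V\in\cV$ is \emph{good} if
\begin{equation}\label{good}
|\phi_k'(z)|\le\theta^k\hR(\phi_k(z))\qquad\text{for all }z\in V\text{ and }1\le k\le m_\phi .
\end{equation}
An integer $n$ is a \emph{good time} of $x$ if $x$ lies in the image of a good branch of order $n$. We say that this time \emph{lands} in the domain of that branch.
\end{defi}

The branch is determined by $x$ and $n$, because two branches of the same order on $V$ which agree at one point coincide.

\begin{lemm}\label{basic}
Let $\phi$ be a good branch on $V$.
\begin{enumerate}
\item Each $\phi_k$ is good, and $\phi_k(V)$ is contained in every $V'\in\cV$ that it meets.
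\item If $\psi$ is a good branch on $V'\supset\phi(V)$, then $\psi\circ\phi$ is good.
\item $\big|\log|\phi'(z)|-\log|\phi'(z')|\big|\le D|z-z'|^\alpha$ on $V$, with $D$ independent of $\phi$.
\item If $m$ is a good time of $x$ and $n>m$, then $n$ is a good time of $x$ if and only if $n-m$ is a good time of $f^m(x)$.
\item All points of $\phi(V)$ have the same good times up to $m_\phi$.
\end{enumerate}
\end{lemm}

\begin{proof}
The invariance of $Q$ gives $\phi_k(V)\cap Q=\emptyset$, which proves (1). The chain rule and $|\phi'|\le\theta^{m_\phi}$ prove (2).

For (3), let $y$ maximize $R$ on the closure of $\phi_k(V)$. By \eqref{good}, $\phi_k$ is Lipschitz with constant $\theta^kR(y)/\e$, so $\phi_k(V)\subset B(y,R(y))$. By \eqref{Rdef}, the values of $\log|f'|\circ\phi_k$ at $z$ and $z'$ differ by at most $(\theta^k|z-z'|/\e)^\alpha$. Now sum over $k$.

Part (4) follows from (1) and (2). For (5), suppose that a point of $\phi(V)$ has a good time $j<m_\phi$, with branch $\psi$. By (1) and uniqueness, $\phi=\psi\circ\phi_{m_\phi-j}$. So the image of $\psi$ contains $\phi(V)$.
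\end{proof}

Call a good branch \emph{primitive} if its order is the first good time of the points in its image. Primitive branches have disjoint images, and every good branch is in a unique way a composition of primitive ones.

We form a directed graph with vertex set $\cV$. Each primitive branch on $V$ with image in $V'\in\cV$ is an edge from $V'$ to $V$. We identify paths from $V'$ to $V$ with good branches on $V$ having image in $V'$. A \emph{component} is a strongly connected component containing at least one edge.

For a component $\cC$, let $(\Sigma_\cC,\sigma)$ be the shift on its infinite paths, and let $m(\omega)$ be the order of the first edge of $\omega$. The closures of the images of the initial subpaths of $\omega$ shrink to a point $\pi(\omega)$. The map $\pi$ is continuous and $f^{m(\omega)}(\pi(\omega))=\pi(\sigma\omega)$. It is at most two-to-one, since distinct paths with the same number of edges have disjoint open images. Periodic paths are dense in $\Sigma_\cC$, so $\pi(\Sigma_\cC)\subset\Omega$.

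\subsection{The Key Lemma}

The following lemma is proved in Section~\ref{s:key}.

\begin{lemm}[Key Lemma]\label{key}
For every $h>h_*$ there are $\tau>0$ and a scheme with $\log(1/\theta)<h$ having the following property. Let $X_n$ be the set of $x\in\Omega$ such that
\begin{enumerate}
\item[(i)] $x,f(x),\dots,f^{n-1}(x)\notin Q$;
\item[(ii)] $|(f^n)'(x)|\ge e^{nh_*}$;
\item[(iii)] $x$ has at most $\tau n$ good times smaller than $n$.
\end{enumerate}
For large $n$, the set $X_n$ is covered by at most $e^{nh}$ intervals $Z$ such that $f^n$ is injective on $Z$ and $|f^j(Z)|\le\theta^{n-1-j}$ for $0\le j<n$.
\end{lemm}

Fix $h>h_*$ and such a scheme.

\begin{lemm}\label{count}
Each component has $O(e^{nh})$ edges of order $n$. If $f$ is transitive, the number of all primitive branches of order $n$ is $O(e^{nh})$.
\end{lemm}

\begin{proof}
Fix $z\in V\in\cV$, and consider the primitive branches $\phi$ of order $n$ on $V$ with $\phi(z)\in\Omega$. The points $\phi(z)$ are distinct and satisfy (i) and (iii). At most $e^{nh}$ of them satisfy (ii), since each $Z$ contains at most one point of $f^{-n}(z)$. For the others, Lemma~\ref{basic}(3) shows that $|\phi(V)|$ is at least a constant times $e^{-nh_*}$. These images are disjoint, so their number is $O(e^{nh_*})$.

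If $f$ is transitive, take any $z\in V\cap K$. If $V$ is a vertex of a component with infinitely many edges, then infinitely many infinite paths start at $V$. Take one of them, $\omega$, with $z=\pi(\omega)\notin\partial V$. Then $\phi(z)\in\Omega$ for every edge $\phi$ of the component ending at $V$.
\end{proof}

\subsection{Lifting measures}

Let $\nu$ be an ergodic measure on $\Sigma_\cC$ with $\bar m:=\int m\,d\nu<\infty$. Define
$$
\rho_\nu:=\frac1{\bar m}\sum_{j\ge0}f^j_*\pi_*(\nu|_{\{m>j\}}).
$$
This is an ergodic invariant probability measure, and
\begin{equation}\label{abramov}
h_{\rho_\nu}=\frac{h_\nu(\sigma)}{\bar m},\qquad
\chi_{\rho_\nu}=\frac1{\bar m}\int\log|(f^{m(\omega)})'(\pi(\omega))|\,d\nu(\omega)>0 .
\end{equation}
The first equality is Abramov's formula for the tower with roof $m$. The projection $(\omega,j)\mapsto f^j(\pi(\omega))$ of the tower is countable-to-one, so it preserves entropy. See also \cite[Theorem 5.1]{Z}.

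\begin{lemm}\label{lift}
Every ergodic $\mu$ with $h_\mu>h$ is of the form $\rho_\nu$, for some component $\cC$ and some ergodic $\nu$ on $\Sigma_\cC$ with $\bar m<\infty$.
\end{lemm}

\begin{proof}
Choose $h_1\in(h,h_\mu)$. The measure $\mu$ is non-atomic and $\chi_\mu\ge h_\mu>h_*$. By \eqref{BK} and Birkhoff's theorem there are $a>0$, $n_0$, and $A\subset\Omega$ with $\mu(A)>3/4$ such that, for $x\in A$ and $n\ge n_0$, conditions (i) and (ii) hold and $\mu(B_n(x,a))\le e^{-nh_1}$.

Fix $k$ with $\theta^k<a$. If an interval $Z$ from the Key Lemma contains $x\in A$, then $Z\cap K\subset B_{n-k}(x,a)$. Hence
$$
\mu(A\cap X_n)\le e^{nh-(n-k)h_1}\to0 .
$$
So for large $n$, the points with more than $\tau n$ good times below $n$ have measure at least $1/2$.

We now pass to the natural extension $(\widetilde f,\widetilde\mu)$, as in \cite[Appendix B]{PRL}. Let $Y_k$ be the set of orbits $(x_i)_{i\in\mathbb Z}$ such that $k$ is a good time of $x_{-k}$. By Lemma~\ref{basic}(1), these sets decrease. By the preceding paragraph, $\frac1n\sum_{k\le n}\widetilde\mu(Y_k)\ge\tau/2$ for large $n$. So $Y=\bigcap_kY_k$ has positive measure.

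By Lemma~\ref{basic}, the return times to $Y$ of an orbit in $Y$ are exactly the good times of $x_0$. Assign to this orbit the path of successive primitive branches of $x_0$. This assignment intertwines the first return map with the shift, and $\pi$ of the path is $x_0$. Let $\nu$ be the image of the normalized restriction $\widetilde\mu|_Y$. It is ergodic, hence carried by one component. Kac's formula gives $\bar m=1/\widetilde\mu(Y)$ and $\rho_\nu=\mu$.
\end{proof}

\section{Analyticity and equilibria. Proof of Theorem B}

\subsection{Symbolic dynamics}

We recall some results from \cite[Chapter 2]{MU}. Let $\Sigma$ be the edge shift of a strongly connected graph with finitely many vertices and at most countably many edges. Let $\Phi:\Sigma\to\R$ be H\"older, meaning that its oscillation on cylinders of length $k\ge1$ is exponentially small in $k$. Write $S_k\Phi$ for its Birkhoff sums, and put
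$$
\sP(\Phi):=\lim_{k\to\infty}\frac1k\log\sum_{|w|=k}\exp\sup_{[w]}S_k\Phi .
$$
\begin{enumerate}
\item[(F1)] $\sP(\Phi)$ is finite if and only if the sum for $k=1$ is finite. We have $h_\nu(\sigma)+\int\Phi\,d\nu\le\sP(\Phi)$ for each invariant probability measure $\nu$ with $\Phi\in L^1(\nu)$. The supremum of the left side over ergodic measures using finitely many edges is $\sP(\Phi)$.
\item[(F2)] If $\sP(\Phi)<\infty$, there is a unique invariant \emph{Gibbs measure} $\nu$, one for which $\nu[w]$ is uniformly comparable to $\exp(S_k\Phi-k\sP(\Phi))$ on each cylinder $[w]$ of length $k$. It is ergodic. If $\Phi\in L^1(\nu)$, it is the unique measure giving equality in (F1).
\item[(F3)] If there is just one vertex and $\sP(\Phi)<\infty$, then $e^{\sP(\Phi)}$ is a simple isolated eigenvalue of the transfer operator on bounded H\"older functions. The dual operator has a corresponding eigenmeasure, with respect to which the Gibbs measure has a density bounded away from $0$ and $\infty$.
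\end{enumerate}

On $\Sigma_\cC$ consider the potential
$$
\Phi_{t,p}(\omega):=-t\log|(f^{m(\omega)})'(\pi(\omega))|-p\,m(\omega).
$$
It is H\"older by \eqref{good} and Lemma~\ref{basic}(3). Denote its pressure by $\sP_\cC(t,p)$. Let $P_\cC(t)$ be the supremum of $h_{\rho_\nu}-t\chi_{\rho_\nu}$ over ergodic $\nu$ on $\Sigma_\cC$ with $\bar m<\infty$. The function $P_\cC$ is continuous and $P_\cC\le P$. By \eqref{abramov},
\begin{equation}\label{free}
h_\nu(\sigma)+\int\Phi_{t,p}\,d\nu=\bar m\,(h_{\rho_\nu}-t\chi_{\rho_\nu}-p).
\end{equation}
So (F1) gives
\begin{equation}\label{sign}
\sP_\cC(t,p)\le0\iff p\ge P_\cC(t).
\end{equation}

\subsection{The tail estimate}

Let $H(t_0)>h_*$. Choose $h\in(h_*,H(t_0))$ and a scheme from the Key Lemma. The function $u\mapsto(1-u)h+uP(t_0/u)$ takes the value $P(t_0)$ at $u=1$, and its left derivative there is at least $H(t_0)-h>0$. So there is $u\in(0,1)$ such that
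$$
q(t):=(1-u)h+uP(t/u)
$$
satisfies $q(t_0)<P(t_0)$. If $\mu\in\sM$ and $h_\mu\le h$, then
\begin{equation}\label{low}
h_\mu-t\chi_\mu=(1-u)h_\mu+u\big(h_\mu-(t/u)\chi_\mu\big)\le q(t).
\end{equation}
By Lemma~\ref{lift}, therefore, $P=\max_\cC P_\cC$ near $t_0$. Call $\cC$ \emph{dominant} if $P_\cC(t_0)=P(t_0)$. There is a neighbourhood of $t_0$ on which $P$ is the maximum of $P_\cC$ over the dominant components, and on which $P_\cC>q$ for each of them. Below, $t$ lies in this neighbourhood and $\cC$ is dominant.

Write $\|\phi'\|=\sup|\phi'|$. By \eqref{sign}, $\sP_\cC(t/u,P(t/u))\le0$. Hence by (F1) the sum of $\|\phi'\|^{t/u}$ over the edges of order $n$ is $O(e^{nP(t/u)})$. H\"older's inequality and Lemma~\ref{count} give, for the sums over these edges,
\begin{equation}\label{tail}
\sum_{m_\phi=n}\|\phi'\|^t\le\Big(\sum_{m_\phi=n}1\Big)^{1-u}\Big(\sum_{m_\phi=n}\|\phi'\|^{t/u}\Big)^u=O(e^{nq(t)}).
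\end{equation}
Thus $\sP_\cC(t,p)$ is finite for $p>q(t)$. Being convex in $p$, it is continuous there. By \eqref{sign}, $\sP_\cC(t,P_\cC(t))=0$.

\subsection{Equilibrium states}

Let $\nu_t$ be the Gibbs measure of $\Phi_{t,P_\cC(t)}$. The cylinder of a path $\phi$ satisfies
\begin{equation}\label{gibbs}
\nu_t[\phi]\asymp e^{-P_\cC(t)m_\phi}\|\phi'\|^t .
\end{equation}
By \eqref{tail}, $\nu_t(m=n)$ decays exponentially. Since $\Lambda^{-m_\phi}\le|\phi'|\le1$, the potential is integrable. By (F2) and \eqref{free}, $\rho_{\nu_{t_0}}$ is an equilibrium state at $t_0$.

Conversely, an ergodic equilibrium state at $t_0$ has entropy greater than $h$, by \eqref{low}. So it equals $\rho_\nu$ for some $\nu$ on a component, which must be dominant. By \eqref{free} and (F2), $\nu$ is the Gibbs measure. Hence the ergodic equilibrium states at $t_0$ are exactly the measures $\rho_{\nu_{t_0}}$ of the dominant components.

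\subsection{Analyticity and statistical properties}\label{ss:loops}

Fix a vertex $V_0$ of $\cC$. Let $\cR$ be the set of \emph{loops}, that is paths from $V_0$ to $V_0$ which do not visit $V_0$ in between.

By \eqref{gibbs} and Lemma~\ref{basic}(3), $\nu_t[\phi\circ\psi]\asymp\nu_t[\phi]\nu_t[\psi]$ for consecutive paths. From each vertex fix a path to $V_0$. Given any past, this path is followed with probability bounded away from $0$. So the probability of avoiding $V_0$ for $j$ steps is $O(\xi^j)$, with $\xi<1$. The same comparison gives $\int e^{aS_jm}\,d\nu_t\le C^j$ for small $a>0$. Hence the first loop has order greater than $n$ with probability $O(\xi^j+C^je^{-an})$, for every $j$. Taking $j$ to be a small multiple of $n$, we find $b>0$ with
\begin{equation}\label{looptail}
\sum_{\phi\in\cR}e^{-(P_\cC(t)-b)m_\phi}\|\phi'\|^t<\infty .
\end{equation}

On the full shift with alphabet $\cR$, define the potential as before, and let $\widehat\sP(t,p)$ be its pressure. The normalized restriction of $\nu_t$ to paths starting at $V_0$ is invariant under this shift and satisfies \eqref{gibbs}. It is therefore the Gibbs measure, and
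\begin{equation}\label{zero}
\widehat\sP(t,P_\cC(t))=0 .
\end{equation}

We use \eqref{looptail} at $t_0$, the bound $\big|\log|\phi'|\big|\le m_\phi\log\Lambda$, and Lemma~\ref{basic}(3). They show that the series defining the transfer operator converges in operator norm, uniformly for $(t,p)$ in a complex neighbourhood of $(t_0,P(t_0))$. By (F3) and analytic perturbation of a simple isolated eigenvalue, $\widehat\sP$ is real analytic near this point. Since $m_\phi\ge1$, we have $\partial\widehat\sP/\partial p\le-1$. By \eqref{zero} and the Implicit Function Theorem, $P_\cC$ is real analytic near $t_0$. This proves part (1) of Theorem B.

Young's theorems \cite[Theorems 1, 3 and 4]{Y} apply to a tower over a full shift whose reference measure has a H\"older logarithmic Jacobian, and whose roof has an exponential tail and greatest common divisor $1$. They give exponential decay of correlations and the Central Limit Theorem for the absolutely continuous invariant measure, for observables that are H\"older with respect to the separation time.

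Take the tower over $\cR^{\mathbb N}$ with roof $m_\phi$ and the eigenmeasure from (F3). Its invariant measure projects to $\rho_{\nu_{t_0}}$, and \eqref{looptail} is the tail condition. H\"older functions on $K$ lift to H\"older observables, because all the maps $\phi_k$ are contractions. Let $d$ be the greatest common divisor of the orders of the loops. The levels divisible by $d$ form a tower for $f^d$ to which the theorems apply. This gives exponential mixing with period $d$. The Central Limit Theorem for a function $\psi$ follows from the one for $\sum_{j<d}\psi\circ f^j$ under $f^d$. Part (2) is proved.

\subsection{The transitive case}\label{ss:trans}

Assume that $f$ is transitive. Put
$$
S:=\bigcup_{n\ge1}f^n\big((\Crit\cup\,\partial\hI\cup Q)\cap K\big).
$$
Let $G$ be the set of $x\in K$ whose forward orbit avoids $S$ and for which
$$
\liminf_{n\to\infty}\tfrac1n\log|(f^n)'(x)|>\log(1/\theta).
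$$
Such an orbit avoids $\Crit\cup\,\partial\hI\cup Q$. The set $G$ is \emph{completely invariant}: a point $x\in K$ is in $G$ if and only if $f(x)$ is. By Lemma~\ref{sard} and Ruelle's inequality, $G$ has full measure for each ergodic measure of entropy greater than $h$. For $V\in\cV$, let $G_V$ be the set of $x\in G$ with infinitely many good times landing in $V$.

\begin{lemm}\label{sync}
The set $G_V$ is completely invariant. If it is non-empty, it is dense in $K$.
\end{lemm}

\begin{proof}
Lemma~\ref{basic}(1) gives $f(G_V)\subset G_V$. Conversely, let $f(x)\in G_V$. Near $f(x)$ there is a local inverse $g$ of $f$ with $g(f(x))=x$ and with values in $\hI$, such that $|g'|$ is bounded and $\hR\circ g$ is bounded away from $0$. Let $\phi$ be the branch of a large good time $n$ of $f(x)$. By Lemma~\ref{basic}(3) and the definition of $G$, we have $\|\phi'\|=o(\theta^n)$. So $g\circ\phi$ is defined and satisfies \eqref{good}. Hence $x\in G_V$.

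By Lemma~\ref{cover}, the iterated preimages of any point are dense in $K$. This gives the last assertion.
\end{proof}

Call a component \emph{rich} if it carries an ergodic $\nu$ with $\bar m<\infty$ and $h_{\rho_\nu}>h$. Dominant components are rich, by \eqref{low}. For such $\nu$ and almost every $\omega$, the point $\pi(\omega)$ lies in $G$. Its orbit then avoids the end points of the vertices, so the numbers $S_km(\omega)$ are good times of it. Hence $\rho_\nu(G_V)=1$ for every vertex $V$ that $\nu$ visits.

By Lemma~\ref{sync}, every $V'\in\cV$ then contains a point of $G_V$. A good time of this point landing in $V$ gives a path from $V'$ to $V$. So a rich component can be reached from every vertex, and therefore \emph{there is only one rich component}. This proves that $P$ is analytic near $t_0$ and that the equilibrium state is unique.

Finally, let $f$ be topologically mixing. The measure $\nu_{t_0}$ visits $V_0$, so $G_{V_0}$ is dense. For each large $k$ there is thus a point of $G_{V_0}$ in $V_0\cap f^{-k}(V_0)$. Let $\phi$ be the branch of one of its good times $n>k$ landing in $V_0$. Both $\phi$ and $\phi_{n-k}$ are paths from $V_0$ to $V_0$, so $d$ divides $k$. Hence $d=1$, and Theorem B is proved. \qed

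\section{Conformal measure. Proof of Theorem A}

Let $f$ be transitive with $\gamma(f)=0$, and let $t\in(t_-,t_+)$. Then $H(t)>0=h_*$, so the preceding section applies at $t_0=t$. It remains to prove part 2 and the assertions about the density. We keep the notation $\cC$, $V_0$, $\cR$, and write $P=P(t)$. We choose $h$ so small that also $h<P+t\chisup$.

\subsection{Construction}

Let $\hmu$ be the projection of the eigenmeasure on $\cR^{\mathbb N}$. It is absolutely continuous with respect to $\rho_t$. So it is non-atomic and carried by $V_0\cap G_{V_0}$. For a good branch $\phi$ on $V_0$, define a measure on $\phi(V_0)$ by
$$
\hmu_\phi(A):=\int_{\phi^{-1}(A)}e^{-Pm_\phi}|\phi'|^t\,d\hmu .
$$
By \eqref{zero} the eigenvalue is $1$, which means that $\hmu=\sum_{\phi\in\cR}\hmu_\phi$.

Call a good branch on $V_0$ an \emph{entry} if its order is the first good time landing in $V_0$. Entries have disjoint images, which cover $G_{V_0}$. The entries with image in $V_0$ are the loops. Put
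$$
\mu:=\sum_{\psi\text{ entry}}\hmu_\psi .
$$
This measure is non-atomic, is carried by $G_{V_0}$, and equals $\hmu$ on $V_0$. Every good branch $\phi$ on $V_0$ is the composition of an entry with finitely many loops. Hence
\begin{equation}\label{restr}
\mu|_{\phi(V_0)}=\hmu_\phi .
\end{equation}

We check that $\mu$ is $(t,P)$-conformal. By complete invariance it suffices to consider $A\subset G_{V_0}$. Split $A$ into countably many pieces, each contained in the image of a good branch $\phi$ on $V_0$ of order at least $2$. The branch $f\circ\phi$ is good too. Comparing \eqref{restr} for $\phi$ and for $f\circ\phi$ gives the required identity on each piece.

\subsection{Finiteness}

By Lemma~\ref{cover}, every Borel set $A\subset G$ is a disjoint union
\begin{equation}\label{split}
A=\bigcup_{j\le N}f^j(A_j),
\end{equation}
where $A_j\subset V_0\cap G$ is Borel and $f^j$ is injective on $A_j$. Here we used that $f$ is locally injective on $G$. For $t\ge0$ this gives $\mu(K)\le\sum_{j\le N}e^{jP}\Lambda^{jt}\mu(V_0)<\infty$.

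Let $t<0$. Each vertex $V$ of $\cC$ has finite measure, because some good branch maps it into $V_0$. Let $\mathcal E$ be the set of good branches on vertices of $\cC$ whose order is the first good time landing in a vertex of $\cC$. Their images cover $G_{V_0}$. Choose $h'$ with $h<h'<P+t\chisup$. By conformality and Lemma~\ref{trunc}, the image of $\phi\in\mathcal E$ has measure $O(e^{-h'm_\phi})$. So it is enough to show that $\sum_{\phi\in\mathcal E}e^{-h'm_\phi}<\infty$.

The corresponding sum over all primitive branches is finite by Lemma~\ref{count}. A component $\cC'\ne\cC$ is not rich, so $P_{\cC'}(0)\le h$. By \eqref{sign}, $\sP_{\cC'}(0,h')\le h-h'<0$. Hence the sum over all paths in $\cC'$ is finite too. Each element of $\mathcal E$ is a composition of a bounded number of factors, each of which is a primitive branch or a path in such a component $\cC'$. This proves finiteness.

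Let $\mu_t$ be the normalization of $\mu$. Choose a path from $V_0$ to $V_0$ whose image has its closure in $V_0$. By ergodicity, almost every sequence of loops contains this path infinitely often. So $\hmu$-almost every point, and hence $\mu_t$-almost every point, is conical.

\subsection{Uniqueness}

Let $\mu'$ be any $(t,p)$-conformal probability measure. If $A\subset K$ is compact, the least points of the fibres of $f|_A$ form a Borel set which $f$ maps bijectively onto $f(A)$. So $\mu'(A)=0$ implies $\mu'(f(A))=0$. By Lemma~\ref{cover}, $\mu'$ is positive on non-empty open subsets of $K$. For each good branch $\phi$ on $V_0$ we therefore have
\begin{equation}\label{lower}
\mu'(\phi(V_0))=\int_{V_0}e^{-pm_\phi}|\phi'|^t\,d\mu'\asymp e^{-pm_\phi}\|\phi'\|^t .
\end{equation}
Compositions of $k$ loops have disjoint images. Summing over them gives $\widehat\sP(t,p)\le0$, so $p\ge P$ by \eqref{zero}.

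Suppose $p=P$. By \eqref{lower} there is $c>0$ such that $\mu'\ge c\mu_t$ on each set $\phi(V_0)$ taken as a whole. These intervals are nested or disjoint, and each point of $G_{V_0}$ lies in arbitrarily short ones. Hence $\mu'(O)\ge c\mu_t(O)$ for open sets $O$, and so $\mu'\ge c\mu_t$ as measures.

Take the largest such $c$. The measure $\mu'-c\mu_t$ is conformal. If it were non-zero, the same argument would show that it dominates a positive multiple of $\mu_t$, contradicting the choice of $c$. Thus $\mu'=\mu_t$. Ergodicity follows, because the restriction of $\mu_t$ to a completely invariant set is conformal.

\subsection{The density}

The Jacobian of $\mu_t$ is positive on $G$, so $f_*\mu_t\ll\mu_t$. The measure $\rho_t$ is a countable sum of forward images of measures absolutely continuous with respect to $\hmu$. Hence $\rho_t\ll\mu_t$.

By (F3), $\rho_t\ge c\mu_t$ on $V_0$ for some $c>0$. In the decomposition \eqref{split}, invariance gives
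$$
\rho_t(f^j(A_j))\ge\rho_t(A_j)\ge c\mu_t(A_j),\qquad\text{while}\quad
\mu_t(f^j(A_j))=\int_{A_j}e^{jP}|(f^j)'|^t\,d\mu_t .
$$
So $\mu_t\ll\rho_t$. For $t\ge0$ the integrand is bounded, so $d\rho_t/d\mu_t$ is bounded away from $0$. Theorem A is proved. \qed

\section{Proof of the Key Lemma}\label{s:key}

Along each orbit we define a radius at which the orbit can be pulled back with bounded distortion. We then count the subdivisions needed to follow this radius. They are expensive only at rare moments, called cuts.

\subsection{Constants}

Let $\eta\in(0,\min\{1,h\})$ be small, and put $\theta=e^{-\eta}$. We make the following choices, in this order.

\smallskip
(1) Choose $\alpha$, $\gamma\le\gamma(f)+\eta$ and $C_0$ with $N_\alpha(\delta)\le C_0\delta^{-\gamma}$ for all $\delta\le1$. Take $M_0$ from Lemma~\ref{trunc}. Choose $c>0$ with $(2c)^\alpha/(1-\theta^{2\alpha})\le\log2$. Put $C_1:=(C_0+\Lambda+2)\lceil4/c\rceil$.

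\smallskip
(2) Choose $\tau>0$ so small that $(M_0+1)\tau\le\eta$ and $(2C_1)^{4\tau}\le e^\eta$. We also require that, for large $n$, there are at most $e^{\eta n}$ ways to choose five subsets of $\{0,\dots,\lceil n(\chisup+2)\rceil\}$, each with at most $\tau n$ elements.

\smallskip
(3) Choose $\delta,\kappa\in(0,\Lambda^{-1/\tau})$ with $\kappa<1/4$ and
\begin{equation}\label{kappa}
(1-4\kappa)^{-1}\exp\frac{(4\kappa)^\alpha}{1-\theta^{2\alpha}}\le\theta^{-1}.
\end{equation}
Choose $\e\in(0,1)$ smaller than the distances between the components of $\hI$, and such that $R\ge\e$ on $\{x\in\hI:|f'(x)|\ge\delta\}$.

\smallskip
(4) Extend $f|_{\hI}$ to a continuous self-map of a compact interval $I$. Put $M:=2|I|/(\kappa\e)+2$, and choose $\kappa'\in(0,\kappa)$ with $\log M\log\Lambda\le\eta\log(1/\kappa')$.

\smallskip
For a continuous interval map, the recurrent points lie in the closure of the periodic points \cite{CH}. So there is a finite union $Q$ of periodic orbits of the extension such that each point of $\Omega$ is within $\kappa'\e$ of $Q$. Let $\cV$ consist of the components of $\R\setminus Q$ which meet $\Omega$ and have length at most $\kappa\e$. This defines the scheme.

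The longer components of $\R\setminus Q$ have at most $M$ end points in total. Every point of $\Omega\setminus Q$ outside $\bigcup\cV$ is within $\kappa'\e$ of one of these end points.

\subsection{Radii and cuts}

Let $x\in X_n$ and $x_i=f^i(x)$. Put $r_0=\min\{\e,R(x_0)\}$. For $1\le i<n$, put
$$
\widetilde r_i:=\theta^2|f'(x_{i-1})|\,r_{i-1}.
$$
If $\widetilde r_i<\min\{\e,R(x_i)\}$, let $r_i=\widetilde r_i$. Otherwise call $i$ a \emph{cut}, and define $r_i$ by the first of the following cases that applies.
\begin{itemize}
\item[(D)] If $R(x_i)<\e$, let $r_i=R(x_i)$. The \emph{depth} of the cut is $k_i:=\lceil-\log|f'(x_i)|\rceil$.
\item[(G)] If $i$ is a good time of $x$, let $r_i=\e$.
\item[(B)] If $x_i\in\bigcup\cV$, let $r_i=\kappa\e$.
\item[(O)] Otherwise, let $r_i=\kappa'\e$.
\end{itemize}
We count $0$ as a cut of kind (D) if $R(x_0)<\e$. In all cases
$$
0<r_i\le\min\{\e,R(x_i)\},\qquad r_i\le\widetilde r_i .
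$$
At a cut of kind (G), (B) or (O), we have $\widetilde r_i\ge\e$. Put $s_i=s_i(x):=r_i/|(f^i)'(x)|$. Then $s_i\le\theta^2s_{i-1}$, with equality if $i$ is not a cut.

\emph{For large $n$ there are at most $\tau n$ cuts of each kind.} For (G) this is condition (iii). At a cut of kind (D) we have $|f'(x_i)|<\delta$. Since $|(f^n)'(x)|\ge1$, there are at most $n\log\Lambda/\log(1/\delta)$ such times. After a cut of kind (B), at least $\log(1/\kappa)/\log\Lambda$ steps are needed before $\widetilde r_i\ge\e$ can hold again. The same is true for (O) with $\kappa'$ in place of $\kappa$. In particular, by (4),
\begin{equation}\label{Ocost}
M^{\#\{\text{cuts of kind (O)}\}}\le Me^{\eta n}.
\end{equation}

By Lemma~\ref{trunc} and (ii),
$$
\sum_{i<n}\max\{-\log|f'(x_i)|-M_0,\,0\}\le n(\chisup+\eta-h_*).
$$
Hence the depths satisfy
\begin{equation}\label{depth}
\sum k_i\le n(\chisup+\eta-h_*)+(M_0+1)\tau n\le n(\chisup-h_*+2\eta).
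\end{equation}

The \emph{type} of $x$ is the list of its cuts, with their kinds and depths. It is determined by the four sets of cuts and the set of partial sums of the depths. By (2), there are at most $e^{\eta n}$ types. We fix one and consider only points of that type.

\subsection{Small sets}

Call a set $E$ of such points \emph{$i$-small} if $\diam E\le c\,s_i(y)$ for every $y\in E$. Let $Z$ be its closed convex hull, and let $y\in E$. We claim that $f^j$ is defined on $Z$ with $|(f^j)'(z)/(f^j)'(z')|\le2$ for all $j\le i+1$, and that
\begin{equation}\label{size}
|f^j(Z)|\le2c\,\theta^{2(i-j)}r_j(y)\qquad\text{for }j\le i .
\end{equation}
We use induction on $j$. The distortion bound for $f^j$, together with $s_i\le\theta^{2(i-j)}s_j$, gives \eqref{size}. Then $f^j(Z)\subset B(y_j,R(y_j))$, and by \eqref{Rdef} the oscillation of $\log|f'|$ on $f^j(Z)$ is at most $(2c\theta^{2(i-j)})^\alpha$. The sum of these oscillations is at most $\log2$ by the choice of $c$. This proves the claim.

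In particular, the hull of an $(n-1)$-small set has the properties required in the Key Lemma. It remains to count such sets.

\subsection{Subdivision}

If there is no cut in $(i,j]$, then an $i$-small set splits into at most $2\theta^{-2(j-i)}$ sets that are $j$-small. It suffices to divide its hull into equal parts.

Now let $i\ge1$ be a cut and let $E$ be $(i-1)$-small, with hull $Z$. Suppose we split $f^i(E)$ into pieces such that the piece containing $y_i$ has diameter at most $c\,r_i(y)/2$, for each $y\in E$. By the distortion bound, the corresponding subsets of $E$ are $i$-small. We count the pieces needed in each case.

\smallskip
\emph{Kind (D), depth $k$.} The set $f^i(E)$ is covered by $C_0e^{\gamma k}$ regular intervals. If such an interval $J$ contains $y_i$, then $|J|\le R(y_i)=r_i(y)$. So $C_1e^{\gamma k}$ pieces suffice.

\smallskip
\emph{Kind (G).} By \eqref{size}, $\diam f^i(E)\le\Lambda\e$. Since $r_i=\e$, $C_1$ pieces suffice.

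\smallskip
\emph{Kind (O).} The set $f^i(E)$ lies within $\kappa'\e=r_i$ of at most $M$ points. So $C_1M$ pieces suffice.

\smallskip
\emph{Kind (B).} Let $Z'$ be the set of $z\in Z$ with $z,\dots,f^{i-1}(z)\in\hI$. For $j<i$, the map $f^j$ is monotone on $Z$, and $f^j(Z)$ is shorter than $\e$, so it meets only one component of $\hI$. Hence $Z'$ and $T:=f^i(Z')$ are closed intervals. We claim that every point of $f^i(E)$ is within $\kappa\e=r_i$ of an end point of $T$. Then $C_1$ pieces suffice.

Let $y\in E$, and let $V\in\cV$ contain $y_i$. If the claim fails for $y_i$, then $V\subset T$. The inverse of $f^i|_{Z'}$ then restricts to a branch $\phi$ of order $i$ on $V$. For $1\le k\le i$ we have
$$
\e\le\widetilde r_i\le\theta^{2k}|(f^k)'(y_{i-k})|\,r_{i-k},\qquad r_{i-k}\le\e\hR(y_{i-k}).
$$
Therefore $|\phi_k'(y_i)|\le\theta^{2k}\hR(y_{i-k})$. The distortion of $\phi_k$ is at most $4$, so
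$$
|\phi_k(V)|\le4\kappa\,\theta^{2k}\e\hR(y_{i-k}).
$$
This has two consequences. Since $\hR$ is $1/\e$-Lipschitz, $\hR\ge(1-4\kappa)\hR(y_{i-k})$ on $\phi_k(V)$. And by \eqref{Rdef}, the oscillation of $\log|\phi_k'|$ on $V$ is at most $\sum_{j\ge1}(4\kappa\theta^{2j})^\alpha$. With \eqref{kappa} we get
$$
|\phi_k'(z)|\le\theta^{2k-1}\hR(\phi_k(z))\le\theta^k\hR(\phi_k(z))\qquad\text{for }z\in V .
$$
So $\phi$ is good and $i$ is a good time of $y$. This contradicts the cut being of kind (B), and the claim follows.

\subsection{Conclusion}

At time $0$, the points of the given type split into $0$-small sets. Their number is at most $C_1e^{\gamma k_0}$ if $0$ is a cut, and is bounded by a constant depending on $\e$ otherwise. Multiply all the factors above and sum over the types, using (2), \eqref{Ocost} and \eqref{depth}. We find that $X_n$ is covered by at most
$$
C\,e^{\eta n}\,(2C_1)^{4\tau n}\,\theta^{-2n}\,e^{\eta n}\,e^{n\gamma(\chisup-h_*+2\eta)}
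\le C\exp\big(n[5\eta+\gamma(\chisup-h_*+2\eta)]\big)
$$
sets that are $(n-1)$-small, with $C$ independent of $n$. By \eqref{hstar}, $\gamma(f)(\chisup-h_*)=h_*$. So the expression in square brackets is smaller than $h$ if $\eta$ was chosen small enough. \qed

\section{Sharpness. Proof of Theorem C}

\subsection{A phase transition exactly at the threshold}

We use small fast oscillations mapped near a repelling fixed point, as in the examples of Buzzi \cite{Buz} and Ruette \cite{Ru}. We arrange them so that the pressure can be computed.

Let $\beta$ be large and $L=\beta^r$. For $k\ge2$, put $\ell_k=k\beta^{-k}$ and choose an odd integer $M_k$ with
$$
\tfrac1{20}\le M_kk^3\beta^{-k}\le\tfrac1{10}.
$$
Then $\sum_{k\ge2}M_k\ell_k<1/12$. Choose an odd integer $M_1\in(\beta,\beta+2]$, and define $\ell_1$ by $\sum_{k\ge1}M_k\ell_k=1/3$. For large $\beta$ we have $1/\ell_1\le4(\beta+2)\le L$.

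Put $J=[1,2]$ and $\hI=[0,2/L]\cup J$, and let $f(x)=Lx$ on $[0,2/L]$. Fix an increasing $C^\infty$ homeomorphism $\Theta:[0,1]\to[3/L,3]$ which maps $[1/3,2/3]$ affinely onto $J$ and has all derivatives zero at $0$ and $1$.

Divide $(1,2]$, from right to left, into $M_1$ intervals of length $3\ell_1$, then $M_2$ intervals of length $3\ell_2$, and so on. On each interval of the $k$-th group let $f=L^{1-k}\Theta\circ A$, where $A$ is an affine bijection onto $[0,1]$. The orientations alternate within a group, the first and last being positive. Put $f(1)=0$, and extend $f$ by constants slightly beyond $J$.

On the $k$-th group the $j$-th derivative is $O(L^{-k}\ell_k^{-j})$. For non-integer $r$, the relevant H\"older seminorm on each interval is $O(L^{-k}\ell_k^{-r})$. Since $L^{-k}\ell_k^{-r}=k^{-r}$ for $k\ge2$, and all derivatives vanish at the division points, $f$ is $C^r$.

The first return map to $J$ has $M_k$ affine branches onto $J$ with slope $\pm1/\ell_k$ and return time $k$, for each $k\ge1$. All other points of $(1,2]$ leave $\hI$. Every open set meeting $K$ contains the image of a branch defined on the interior of $J$, and $f(K\cap J)=K$. It follows that $f$ is exact. We have $|f'|\le L$ on $K$, with equality at the fixed point $0$. So $\chisup=\log L$.

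Put $\Psi(t,p):=\sum_kM_k\ell_k^te^{-pk}$, which is the exponential of the pressure of the return system. Every ergodic measure other than $\delta_0$ is induced from that system. For $t\in[0,1]$, Abramov's formula and (F1) give
$$
P(t)=\max\big\{-t\log L,\ \inf\{p:\Psi(t,p)\le1\}\big\}.
$$
The series diverges for $p<(1-t)\log\beta$. The function $\psi(t):=\Psi(t,(1-t)\log\beta)$ is finite, continuous and convex on $[0,1]$. It satisfies $\psi(0)\ge M_1/\beta>1$ and $\psi(1)=1/3$. So there is $t_0\in(0,1)$ with $\psi>1$ on $[0,t_0)$ and $\psi<1$ on $(t_0,1]$. Hence
$$
P(t)>(1-t)\log\beta\quad\text{on }[0,t_0),\qquad P(t)=(1-t)\log\beta\quad\text{on }[t_0,1].
$$

Thus $P$ is not analytic at $t_0$, and $H(t_0)=\log\beta=\chisup/r$. Since $P(t_0)>0$, we have $t_0\in(t_-,t_+)$. For $t\in(t_0,1]$, the measure $\delta_0$ is not an equilibrium state. Neither is any other ergodic measure, because for it the left side of \eqref{free} with $p=P(t)$ is at most $\log\psi(t)<0$. This proves part (1).

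\subsection{A unimodal example}

Here the mechanism is the one behind the phase transition of Chebyshev polynomials \cite{MS}. The exceptional periodic orbit is replaced by a set of positive entropy.

Let $T(u)=1-|2u-1|$. For $k\ge3$ put
$$
Y_0:=\{u:T^n(u)\ge2^{-k}\text{ for all }n\ge0\},\qquad Y:=Y_0\cup\{0,1\}.
$$
The set $Y_0$ avoids $0$, $1/2$ and $1$. It is coded by the subshift forbidding $k$ consecutive zeros, whose entropy $h_k<\log2$ tends to $\log2$. The set $Y$ is compact, nowhere dense and forward invariant. Moreover
$$
T^{-1}(Y)\setminus Y=\{1/2\}\cup\big(T^{-1}(Y_0)\cap[0,2^{-k}]\big)
$$
is at positive distance from $Y$.

Fix a $C^\infty$ function $\vartheta>0$ on $(0,1)$, symmetric about $1/2$, with $\vartheta(v)=v$ near $0$. Put $\Delta=0$ on $Y$. On each gap $(u_1,u_2)$ of $Y$ put
$$
\Delta(u):=(u_2-u_1)\,\vartheta\Big(\frac{u-u_1}{u_2-u_1}\Big).
$$
Near a point of $Y$, the map $T$ is affine and sends gaps to gaps. Also, near each end of a gap, $\Delta$ is the distance to that end. Hence $\Delta\circ T=2\Delta$ on a neighbourhood of $Y$ in $[0,1]$.

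Let $s>r$. Let $g$ be the homeomorphism of $[0,1]$ with $g(0)=0$ whose derivative is a constant multiple of $\Delta^{s-1}$. Off $Y$ it is a $C^\infty$ local diffeomorphism, and its $j$-th derivative is $O(\dist(\cdot,Y)^{s-j})$ for $j\ge1$. So $g$ is $C^r$. The map $g\circ T$ is $C^r$ as well, since near $1/2$ it has the form $1-b|2u-1|^s$.

Put $f:=g\circ T\circ g^{-1}$. Away from $g(Y)$ this map is $C^r$, because $g^{-1}$ is smooth there. Near each point of $g(Y)$ it is affine with slope $\pm2^s$. So $f$ is $C^r$, and it extends affinely beyond $0$ and $1$. For $u\notin Y$ we have
$$
|f'(g(u))|=2\big(\Delta(T(u))/\Delta(u)\big)^{s-1}.
$$

An ergodic measure carried by $g(Y)$ has exponent $s\log2$. Every other ergodic measure gives $g(Y)$ measure zero. It has exponent $\log2$, as one sees by taking Birkhoff sums along the returns to a set where $\Delta$ is bounded away from $0$. Therefore
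$$
P(t)=\max\{(1-t)\log2,\ h_k-ts\log2\}.
$$
This gives $(t_-,t_+)=\R$. The two lines cross at some $t_0<0$, and
$$
\frac{H(t_0)}{\chisup}=\frac{h_k}{s\log2}.
$$
This ratio exceeds $a$ when $k$ is large and $s$ is close to $r$. Theorem C is proved. \qed

\end{document}
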